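\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathcal E}
\newcommand{\JJ}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\src}{\mathcal S}
\newcommand{\ul}{\mathrm{ul}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The 2D cubic NLS with non-decaying data]{Global well-posedness for the 2D defocusing cubic nonlinear Schr\"odinger equation on the cylinder with non-decaying data}
\author{Claude}
\date{Autonomous unpublished manuscript}

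\begin{abstract}
We prove that the defocusing cubic nonlinear Schr\"odinger equation on $\R\times\T$ has a unique global solution for every datum in the uniformly local Sobolev space $H^r_{\ul}$, $r>\frac32$. No smallness is assumed, and no decay or periodicity in the unbounded direction.
\end{abstract}
\maketitle

\section{Introduction}

In this paper we study the defocusing nonlinear Schr\"odinger equation (NLS) with data that are bounded but do not decay at infinity. For localized or periodic data, global existence in the energy subcritical regime follows from the local theory and the conservation of energy; for the cubic equation in two dimensions see Brezis and Gallouet \cite{BG} and Takaoka and Tzvetkov \cite{TT}. For a quasi-periodic or disordered wave train, only the energy per unit volume is finite. Local solutions are still available \cite{BO}. However, the speed of propagation is infinite, and the conservation law does not by itself prevent energy from arriving from arbitrarily far away and accumulating in a bounded region.

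\smallskip
The global problem for such data was brought forward by Dodson, Soffer and Spencer \cite{DSS1}, who solved it on the lattice and, for a regularized nonlinearity, on the line. Global solutions of the true equation were known under structural assumptions: finite Ginzburg--Landau energy (G\'erard \cite{G}), a regular class of limit periodic data (Oh \cite{O}), slow decay \cite{DSS2}, and Gibbs distributed data on the line (Bourgain \cite{B2}). Recently Klaus \cite{K} proved global well-posedness in the modulation space $M^{\infty,1}(\R)$, and Kotani, Wang, Xu and Zhang \cite{KWXZ} constructed global flows without decay assumptions. These two works concern the one dimensional cubic equation, which is completely integrable.

\smallskip
Here we solve the problem for the cubic NLS on the cylinder $\R\times\T$. To our knowledge this is the first global result for the two dimensional cubic equation that allows large data with no structure at all along an unbounded direction. The same proof applies on $\R^2$ to data that are square integrable in one of the two variables.

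\smallskip
The new difficulty is that the two dimensional equation has nontrivial resonances, which transfer energy to high frequencies, and that waves traveling around the cylinder never leave the region where this happens. There is then a feedback: a concentration of energy creates fast waves, and fast waves can gather more energy. The classical bounds on the growth of Sobolev norms \cite{B1,S} are not designed for this situation, in which everything depends on the power of the local energy that appears in them. We show that if unit cells carry energy $O(R)$, then frequencies above $R\log R$ grow at an exponential rate $O(\log R)$. Energy therefore travels at speed $O(R\log R)$, and the distance from which it can be gathered obeys $R'\lesssim R\log R$. This barely excludes blow up; the loss of any power of $R$ would be fatal.

The scheme of following the energy in an expanding region goes back to Fritz and Dobrushin \cite{FD} for particle systems, and local energy norms were used for NLS in \cite{DSS1}. We combine it with time intervals of frequency dependent length, as in Burq, G\'erard and Tzvetkov \cite{BGT}, with the symmetrized multipliers of the $I$-method, and with an angular decomposition of the resonant set in the spirit of \cite{CKSTT,BHHT}.

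\smallskip
We do not settle the case of general bounded data on $\R^2$. There a disc of radius $R$ holds energy $R^2$, and our argument does not close.

\medskip
Let $Y=\T=\R/2\pi\Z$ or $Y=\R$, and let $\Sigma=\R\times Y$. The Cauchy problem under consideration is
\begin{equation}\label{IVP}
\begin{cases}
iu_t+\Delta u=|u|^2u, & (x,y)\in\Sigma,\\
u(0)=\phi .
\end{cases}
\end{equation}
We measure the part of a function at frequency $N$ over the distance that it travels in unit time. Below, $N\ge1$ is dyadic and $P_N$ are the Littlewood--Paley projections of Section \ref{sec-res}.

\begin{definition}
For $\rho\ge1$ and $a\in\R$ let $w_{\rho,a}(x)=(1+\rho^{-2}(x-a)^2)^{-1}$ and
\[
\|f\|_{(\rho,a)}^2=\int_\Sigma w_{\rho,a}(x)|f|^2\,dx\,dy,\qquad \|f\|_{(\rho)}=\sup_{a}\|f\|_{(\rho,a)}.
\]
The space $X^s$ consists of the functions with $\|f\|_{(1)}<\infty$ and
\[
\|f\|_{X^s}=\sup_N N^s\|P_Nf\|_{(N)}<\infty .
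\]
\end{definition}

\begin{remark}
Let $H^r_\ul$ be the space of functions whose $H^r$ norms on the sets $(a,a+1)\times Y$ are uniformly bounded. By \eqref{scales} and \eqref{bern} below, $H^{s+\frac12}_\ul\subset X^s\subset L^\infty\cap H^1_\ul$ for $s>1$.
\end{remark}

We now state our result.

\begin{theorem}[Main Theorem]\label{main}
Let $s>1$ and $\|\phi\|_{X^s}\le D$. Then \eqref{IVP} has a global solution $u$, continuous in time with values in $X^{s'}$ for $1<s'<s$, such that
\begin{equation}\label{growth}
\|u(t)\|_{X^s}\le\exp\exp\big(C(1+|t|)\big),\qquad C=C(s,D).
\end{equation}
It is the only solution in $L^\infty_{\rm loc}(\R;L^\infty\cap H^1_\ul)$. If $\tilde u$ is the solution with datum $\tilde\phi$, where $\|\tilde\phi\|_{X^s}\le D$, then
\begin{equation}\label{holder}
\sup_{|t|\le T}\|u(t)-\tilde u(t)\|_{(1)}\le C(s,D,T)\,\|\phi-\tilde\phi\|_{(1)}^{1/2}.
\end{equation}
\end{theorem}

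\begin{corollary}\label{cor}
Let $\phi$ be a smooth function on $\R^2$, bounded with all its derivatives and periodic in $y$. Then the defocusing cubic NLS has a global smooth solution with datum $\phi$, periodic in $y$, all of whose derivatives are bounded on bounded time intervals, and it is unique in this class. If $\phi(x,y)=\Phi(\nu x,y)$ with $\Phi\in C^\infty(\T^d\times\T)$ and any $\nu\in\R^d$, then $u(t,x,y)=U(t,\nu x,y)$ with $U$ continuous on $\R\times\T^d\times\T$.
\end{corollary}

\begin{remark}
The Main Theorem covers $H^r_\ul$ for $r>\frac32$. For $r<\frac32$ not even the linear flow is bounded from $H^r_\ul$ to $L^\infty$. Indeed, an $L^2$ normalized product bump $f$ of width $1/N$ has $\|f\|_{L^\infty}\sim N$, while dispersion in $x$ gives $\|e^{-i\Delta}f\|_{H^r_\ul}\lesssim N^{r-\frac12}$.
\end{remark}

\section{Isolating the resonances: the symmetrized multiplier}\label{sec-res}

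The dual group $\widehat\Sigma$ is $\R\times\Z$ or $\R^2$, and $d\xi$ denotes its natural measure. Fix a smooth real radial $\chi$ on $\R^2$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Set $P_{\le N}=\chi(-i\nabla/N)$, $P_{>N}=1-P_{\le N}$, $P_1=P_{\le1}$, and $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$. For $N\ge8$ let $\widetilde P_N=P_{\le4N}-P_{\le N/8}$. We will use two pairs of multipliers:
\begin{equation}\label{pairs}
(P,Q)=(P_N,P_N)\qquad\text{or}\qquad (P,Q)=(-N^{-2}\Delta P_N,\widetilde P_N).
\end{equation}
In both cases the symbol $m$ of $PQ$ is real, is supported in $N/2\le|\xi|\le2N$, and satisfies
\begin{equation}\label{msymb}
|\nabla^2m|\lesssim N^{-2},\qquad |m(\xi)-m(\xi')|\lesssim N^{-2}\big||\xi|^2-|\xi'|^2\big| .
\end{equation}

We parametrize the set $\Gamma=\{\xi_1-\xi_2+\xi_3-\xi_4=0\}\subset\widehat\Sigma^4$ by
\begin{equation}\label{param}
\xi_4=\xi,\qquad \xi_1=\xi+k,\qquad \xi_3=\xi+l,\qquad \xi_2=\xi+k+l,
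\end{equation}
so that
\begin{equation}\label{omega}
|\xi_1|^2-|\xi_2|^2+|\xi_3|^2-|\xi_4|^2=-2\,k\cdot l .
\end{equation}
Let $\sigma=m(\xi_1)-m(\xi_2)+m(\xi_3)-m(\xi_4)$ and
\[
\Lambda(f_1,f_2,f_3,f_4)=\int_\Gamma\sigma\,\widehat{f_1}(\xi_1)\overline{\widehat{f_2}(\xi_2)}\,\widehat{f_3}(\xi_3)\overline{\widehat{f_4}(\xi_4)}\,d\xi\,dk\,dl .
\]
Write $\langle f,h\rangle=\int_\Sigma f\bar h$. By Plancherel, $\langle P(|g|^2g),Qg\rangle$ is a constant multiple of the same integral, with all $f_j=g$ and with $m(\xi_4)$ in place of $\sigma$. We may replace $m(\xi_4)$ by $\frac12(m(\xi_2)+m(\xi_4))$, and complex conjugation turns this into $\frac12(m(\xi_1)+m(\xi_3))$. Hence
\begin{equation}\label{symm}
\im\langle P(|g|^2g),Qg\rangle=\im\langle Q(|g|^2g),Pg\rangle=c\,\Lambda(g,g,g,g)
\end{equation}
for an absolute constant $c\in i\R$.

The multiplier $\sigma$ vanishes on the trivial resonances $k=0$ and $l=0$, which only rotate phases. The next lemma bounds it by a nonresonant part and a remainder that is small when two of the frequencies are low.

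\begin{lemma}\label{symbol}
Suppose that $|l|\le|k|$, $|\xi_4|\le2\mu$ and $\min(|\xi_1|,|\xi_2|,|\xi_3|)\le2\mu$. Then
\[
|\sigma|\lesssim N^{-2}\big(|k\cdot l|+\min(\mu,|k|)\,|l|\big).
\]
\end{lemma}

\begin{proof}
Since $\sigma$ is a second difference of $m$, we always have $|\sigma|\lesssim N^{-2}|k||l|$. This suffices if $|k|\le8\mu$. If $|k|>8\mu$, then $|\xi_1|>2\mu$ and two cases remain.

If $|\xi_2|\le2\mu$, then $|k+l|\le4\mu\le|k|/2$. Thus $|k\cdot l|\ge|k|^2/2\ge|k||l|/2$, and the same bound suffices.

If $|\xi_3|\le2\mu$, then $\big||\xi_3|^2-|\xi_4|^2\big|\le4\mu|l|$, and by \eqref{omega} also $\big||\xi_1|^2-|\xi_2|^2\big|\le2|k\cdot l|+4\mu|l|$. We apply the second bound in \eqref{msymb} to $m(\xi_1)-m(\xi_2)$ and to $m(\xi_3)-m(\xi_4)$.
\end{proof}

\section{Function Spaces and Local Conservation Laws}\label{sec-spaces}

The weights $w=w_{\rho,a}$ satisfy $|w'|\le\rho^{-1}w$ and $w(x+h)\le2(1+h^2)w(x)$. Covering $\R$ by intervals of length $\rho$ gives
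\begin{equation}\label{scales}
\|f\|_{(\rho)}\le\|f\|_{(\rho')}\lesssim(\rho'/\rho)^{1/2}\|f\|_{(\rho)},\qquad 1\le\rho\le\rho'.
\end{equation}
By the semigroup property of the Poisson kernel, $w_{\rho,a}*w_{1,0}\lesssim w_{\rho,a}$. Therefore
\begin{equation}\label{cells}
\int_\R w_{\rho,a}(b)\,\|f\|_{(1,b)}^2\,db\lesssim\|f\|_{(\rho)}^2 .
\end{equation}

When $Y=\T$ we regard functions on $\Sigma$ as periodic functions on $\R^2$, so that our multipliers are convolutions with rescaled Schwartz kernels on $\R^2$. The norm $\|\cdot\|_{(\rho)}$ is translation invariant. Hence these multipliers are bounded on it uniformly in $\rho$, and the usual proofs give
\begin{equation}\label{bern}
\begin{gathered}
\|\nabla P_{\le N}f\|_{(\rho)}\lesssim N\|f\|_{(\rho)},\qquad \|P_{\le N}f\|_{L^\infty}\lesssim N\|f\|_{(1)},\\
\|P_Nf\|_{(\rho)}\lesssim N^{-1}\big(\|f\|_{(\rho)}+\|\nabla f\|_{(\rho)}\big).
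\end{gathered}
\end{equation}

Fix a real Schwartz function $\psi$ on $\R$ with $\psi(0)=1$ and $\operatorname{supp}\widehat\psi\subset[-\frac18,\frac18]$, and write $\psi_b(x)=\psi(x-b)$. To $w=w_{\rho,a}$ we associate the weight
\[
W(x)=\int_\R w(b)\,\psi_b(x)^4\,db .
\]
Its Fourier transform is supported in $[-\frac12,\frac12]$, and for an absolute constant $c_0\geq 1$,
\begin{equation}\label{W}
c_0^{-1}w\le W\le c_0w,\qquad |W'|+|W''|+|W'''|\lesssim\rho^{-1}w .
\end{equation}

\begin{lemma}\label{comm}
If $P$ is any of the multipliers in \eqref{pairs} and $\zeta\in\{\psi_b,\psi_b^3\}$, then
\[
\|[P,\zeta]f\|_{L^2}\lesssim N^{-1}\|f\|_{(1,b)}.
\]
\end{lemma}

\begin{proof}
We have $|\zeta(x)-\zeta(x-h)|\lesssim|h|(1+|h|)\,w_{1,b}(x-h)^{1/2}$. The kernel $K$ of $P$ satisfies $\int_{\R^2}|K(z)|\,|z|(1+|z|)\,dz\lesssim N^{-1}$. Now apply Minkowski's inequality.
\end{proof}

Next we record the local conservation laws, for functions in $C^1_tH^\infty(\Sigma)$. Let
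\[
\LL=i\partial_t+\Delta,\qquad j(f,h)=\im(\bar h\,\partial_xf+\bar f\,\partial_xh),\qquad \JJ(f,h)=\int_\Sigma W'j(f,h).
\]
Integration by parts gives
\begin{equation}\label{massid}
\frac d{dt}\re\int_\Sigma Wf\bar h=\JJ(f,h)+\im\int_\Sigma W\big(\bar h\,\LL f+\bar f\,\LL h\big).
\end{equation}
Moving the derivative off $f$ and using \eqref{W}, we find
\begin{equation}\label{flux}
|\JJ(f,h)|\lesssim\rho^{-1}\|f\|_{(\rho)}\big(\|h\|_{(\rho)}+\|\nabla h\|_{(\rho)}\big).
\end{equation}

If $u$ solves \eqref{IVP} and $\NN=|u|^2u$, then \eqref{massid} becomes
\begin{equation}\label{PQid}
\frac d{dt}\re\int_\Sigma W\,Pu\,\overline{Qu}=\JJ(Pu,Qu)+\src_{P,Q},
\end{equation}
where
\[
\src_{P,Q}=\im\int_\Sigma W\big(\overline{Qu}\,P\NN+\overline{Pu}\,Q\NN\big).
\]

Finally, set
\[
e=|u|^2+|\nabla u|^2+\tfrac12|u|^4,\qquad \EE(t,\rho)=\sup_a\int_\Sigma w_{\rho,a}\,e(t).
\]
We apply \eqref{massid} with $f=h=u,\ \partial_xu,\ \partial_yu$, and use the identities
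\begin{gather*}
2\im(\nabla\bar u\cdot\nabla\NN)+\tfrac12\partial_t|u|^4=-2\operatorname{div}\big(|u|^2\im(\bar u\nabla u)\big),\\
j(\partial_xu,\partial_xu)+j(\partial_yu,\partial_yu)=j(-\Delta u,u)+\tfrac12\Delta j(u,u).
\end{gather*}
The result is
\begin{equation}\label{energyid}
\frac d{dt}\int_\Sigma We=\JJ(-\Delta u,u)+\int_\Sigma\big((1+|u|^2)W'+\tfrac12W'''\big)\,j(u,u).
\end{equation}

\section{A priori bounds and global well-posedness for \eqref{IVP}}\label{sec-gwp}

For $\phi\in H^\infty(\Sigma)$, the contraction principle and the tame product estimate give a unique maximal solution in $C_tH^\infty(\Sigma)$. It can be continued as long as $\|u(t)\|_{L^\infty}$ stays bounded. The Main Theorem will follow from a bound on these solutions that does not involve their total mass or energy.

\begin{theorem}\label{apriori}
Let $s>1$, $\phi\in H^\infty(\Sigma)$ and $\|\phi\|_{X^s}\le D$. Then the solution of \eqref{IVP} is global and satisfies \eqref{growth}.
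\end{theorem}

By time reversal we only consider $t\ge0$. By \eqref{scales} and \eqref{bern} there is $E_0=E_0(s,D)\ge1$ such that
\begin{equation}\label{E0}
c_0^2\,\EE(0,\rho)\le E_0\rho\qquad\text{for all }\rho\ge1 .
\end{equation}
Let $\kappa\ge1$ and $R_0\ge2^{20}$ be parameters, and put $\varepsilon=\kappa^{-1}+R_0^{-1}$. Unless stated otherwise, constants now depend only on $s$ and $D$. In particular they do not depend on $\kappa$, $R_0$ or the time interval. Define the increasing functions
\[
R(t)=R_0^{\exp(\kappa t)},\qquad \lambda(t)=\log R(t),\qquad A(t)=R(t)\lambda(t),
\]
\[
\beta_N(t)=R(t)^{1/2}A(t)^{s-1}N^{-s}.
\]
Since $(R/\lambda)'=\kappa R(1-\lambda^{-1})\ge\kappa R/2$, we have
\begin{equation}\label{ode}
\lambda(T)\int_0^TR\,dt\le2\varepsilon R(T),\qquad \lambda(T)\int_0^T\beta_N^2\,dt\le2\varepsilon\beta_N(T)^2 .
\end{equation}
Moreover, for all $t\ge0$,
\begin{equation}\label{betasum}
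\sum_{N\ge A(t)}N\beta_N(t)\lesssim R(t)^{1/2},\qquad \|P_N\phi\|_{(N)}\lesssim\varepsilon^{1/2}\beta_N(t).
\end{equation}

We say that $u$ is \emph{controlled on} $[0,T]$ if for every $t\in[0,T]$,
\begin{equation}\label{control}
\begin{aligned}
\EE(t,R(t))&\le2E_0R(t),\\
\|P_Nu(t)\|_{(N/\lambda(t))}&\le\beta_N(t)\qquad\text{for all }N\ge A(t).
\end{aligned}
\end{equation}
Theorem \ref{apriori} rests on two propositions, which we prove in Sections \ref{sec-source} and \ref{sec-improve}.

\begin{proposition}\label{source}
Let $u$ be controlled on $[0,T]$. Let $N\ge A(T)$, $1\le\rho\le N/\lambda(T)$ and $a\in\R$, and let $W$ be the weight associated to $w_{\rho,a}$. Then for both pairs in \eqref{pairs},
\[
\Big|\int_0^T\src_{P,Q}\,dt\Big|\lesssim\varepsilon\,\beta_N(T)^2 .
\]
\end{proposition}

\begin{proposition}\label{improve}
If $u$ is controlled on $[0,T]$, then
\begin{align}
\|P_Nu(T)\|_{(N/\lambda(T))}&\le C\varepsilon^{1/2}\beta_N(T)\qquad\text{for all }N\ge A(T),\label{imp1}\\
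\EE(T,R(T))&\le(E_0+C\varepsilon^{1/2})R(T).\label{imp2}
\end{align}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{apriori}]
Fix $\kappa$ and $R_0$, depending on $s$ and $D$, so large that $C\varepsilon^{1/2}\le\frac12$ in Proposition \ref{improve} and that \eqref{control} holds at $t=0$. The latter is possible by \eqref{E0} and \eqref{betasum}.

Because $u\in C_tH^\infty$, the function $\EE(t,R(t))$ is continuous, and the functions $N^s\|P_Nu(t)\|_{(N/\lambda(t))}$ are locally equicontinuous. The set $\{N\ge A(t)\}$ decreases with $t$. So the set of $T$ for which $u$ is controlled on $[0,T]$ is closed in the interval of existence, and by Proposition \ref{improve} it is also open. Thus \eqref{control} holds on the whole interval.

For $N\ge A$, \eqref{control} and \eqref{scales} give $\|P_Nu\|_{(N)}\lesssim\lambda^{1/2}\beta_N$. For $N<A$ the same bound follows from \eqref{bern}, since $\|P_Nu\|_{(A)}\lesssim N^{-1}A^{1/2}$. Hence $\|u(t)\|_{X^s}\lesssim A(t)^{s-\frac12}$. In particular $u$ stays bounded, so it is global, and \eqref{growth} holds.
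\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u,\tilde u$ be solutions in $L^\infty([-T,T];L^\infty\cap H^1_\ul)$, and let $v=u-\tilde u$. Then $w_{\rho,a}^{1/2}v\in L^\infty_tH^1\cap W^{1,\infty}_tH^{-1}$, which justifies the weighted mass identity for $v$. It yields
\[
\Big|\frac d{dt}\|v\|_{(\rho,a)}^2\Big|\lesssim\rho^{-1}\|v\|_{(\rho,a)}\|\nabla v\|_{(\rho)}+\|v\|_{(\rho,a)}^2\lesssim\rho^{-1}+\|v\|_{(\rho,a)}^2,
\]
where we used $\|\nabla v\|_{(\rho)}\lesssim\rho^{1/2}$. By Gronwall's inequality,
\begin{equation}\label{stab}
\sup_{|t|\le T}\|v(t)\|_{(1,a)}\le C'\big(\|v(0)\|_{(\rho,a)}+\rho^{-1/2}\big).
\end{equation}
Here $C'$ depends only on $T$ and on the norms of $u,\tilde u$ in the class above. If $v(0)=0$, we let $\rho\to\infty$ and obtain uniqueness.

For existence, let $\phi_n=\psi(x/n)P_{\le n}\phi\in H^\infty(\Sigma)$, with $n$ dyadic. Multiplication by $\psi(x/n)$ moves frequencies by at most $\frac18$, so $\|\phi_n\|_{X^s}\lesssim D$. Also $\|\phi_n-\phi\|_{(\rho,a)}\to0$ for each fixed $\rho$ and $a$. By Theorem \ref{apriori}, the corresponding solutions $u_n$ satisfy \eqref{growth} uniformly in $n$.

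We apply \eqref{stab} to $u_n-u_{n'}$, and let first $n,n'\to\infty$ and then $\rho\to\infty$. This shows that $u_n$ converges in $\|\cdot\|_{(1,0)}$, locally uniformly in time. Since the $u_n$ are uniformly bounded on bounded time intervals, the limit $u$ solves \eqref{IVP}. It satisfies \eqref{growth} by Fatou's lemma. By the equation, each $P_Nu$ is locally Lipschitz in time in the norm $\|\cdot\|_{(N)}$, and together with \eqref{growth} this gives continuity in $X^{s'}$.

Finally, \eqref{holder} follows from \eqref{stab} and \eqref{scales} with $\rho=\max(1,\|\phi-\tilde\phi\|_{(1)}^{-1})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By scaling we may assume that the period is $2\pi$. Then $\phi\in X^s$ for every $s$, and the first claim follows from the Main Theorem.

For the second, let $u_\theta$ be the solution with datum $\Phi(\theta+\nu x,y)$, and put $U(t,\theta,y)=u_\theta(t,0,y)$. Uniqueness gives $u_0(t,x,y)=U(t,\nu x,y)$. The continuity of $U$ follows from \eqref{holder} and the bound $\|f\|_{L^\infty}\lesssim N\|f\|_{(1)}+N^{1-s}\|f\|_{X^s}$, valid for all $N$.
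\end{proof}

\section{Auxiliary lemmata}\label{sec-aux}

Our first lemma measures the set of nearly orthogonal pairs of frequencies. Let $\mathcal A_1=\{|\xi|<2\}$ and $\mathcal A_K=\{K\le|\xi|<2K\}$ for dyadic $K\ge2$.

\begin{lemma}\label{count}
Let $1\le K_2\le K_1\le L$. Let $F,G,H\in L^2(\widehat\Sigma)$ be nonnegative, with $F$ supported in $\mathcal A_{K_1}$ and $G$ supported in $\mathcal A_{K_2}$. Then
\[
\iint_{|k\cdot l|\le L}F(k)G(l)H(k+l)\,dk\,dl\lesssim\frac{L}{(K_1K_2)^{1/2}}\,\|F\|_{L^2}\|G\|_{L^2}\|H\|_{L^2}.
\]
\end{lemma}

\begin{proof}
A rectangle of any orientation with sides $d_1,d_2\ge1$ meets $\widehat\Sigma$ in a set of measure $O(d_1d_2)$. Indeed, when $\widehat\Sigma=\R\times\Z$ this measure is at most the area of the unit neighborhood of the rectangle.

Let $\theta=L/(K_1K_2)$. If $\theta\ge\frac1{100}$, we use Young's inequality, together with $\|G\|_{L^1}\lesssim K_2\|G\|_{L^2}$ and $K_2\le(K_1K_2)^{1/2}\lesssim L(K_1K_2)^{-1/2}$.

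If $\theta<\frac1{100}$, then $K_2>1$, and on the domain of integration the angle between $k$ and $l$ is $\frac\pi2+O(\theta)$. Divide the plane into sectors of aperture comparable to $\theta$, and write accordingly $F=\sum F_\alpha$ and $G=\sum G_\gamma$. Each $\alpha$ interacts with $O(1)$ indices $\gamma$, and conversely.

Fix an interacting pair and a unit vector $n$ in the sector $\alpha$. Then $|k\cdot n^\perp|\lesssim\theta K_1$ on the support of $F_\alpha$, and $|l\cdot n|\lesssim\theta K_2$ on the support of $G_\gamma$. So for any $\xi$, the set $\operatorname{supp}F_\alpha\cap(\xi-\operatorname{supp}G_\gamma)$ lies in a rectangle with sides $O(\theta K_1)$ and $O(\theta K_2)$. As $\theta K_1\ge\theta K_2=L/K_1\ge1$, its measure is $O(\theta^2K_1K_2)$. By Cauchy--Schwarz,
\[
\|F_\alpha*G_\gamma\|_{L^2}\lesssim\theta(K_1K_2)^{1/2}\|F_\alpha\|_{L^2}\|G_\gamma\|_{L^2}.
\]
We pair this with $H$ and sum over the interacting pairs, using Cauchy--Schwarz once more.
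\end{proof}

The second lemma collects the consequences of \eqref{control} at a fixed time, which we omit from the notation.

\begin{lemma}\label{conseq}
Suppose that \eqref{control} holds at time $t$. Let $b\in\R$ and $g=\psi_bu$. Then
\begin{align}
\|u\|_{(\rho)}+\|\nabla u\|_{(\rho)}&\lesssim\max(\rho,R)^{1/2},&&\rho\ge1,\label{c1}\\
\|P_{>M}u\|_{(\rho)}&\lesssim(1+\rho\lambda/M)^{1/2}\beta_M,&&\rho\ge1,\ M\ge1,\label{c2}\\
\|u\|_{L^\infty}+\sum_\mu\mu\|P_\mu g\|_{L^2}&\lesssim A^{1/2}.\label{c3}
\end{align}
Moreover, for dyadic $M\ge A/16$,
\begin{align}
M^{-1}\sum_{\mu\le M}\mu\|P_\mu\LL g\|_{L^2}&\lesssim A^{1/2},\label{c4}\\
\|P_Mg\|_{L^2}+M^{-1}\|P_M\LL g\|_{L^2}&\lesssim\|P_{>M/64}u\|_{(1,b)}.\label{c5}
\end{align}
\end{lemma}

\begin{proof}
The bound \eqref{c1} follows from \eqref{control} and \eqref{scales}.

For every $N$ we have $\|P_Nu\|_{(\max(R,N/\lambda))}\lesssim\beta_N$. For $N\ge A$ this is \eqref{control}. For $N<A$ it follows from \eqref{bern} and \eqref{c1}, since then $N^{-1}R^{1/2}\le\beta_N$. Using \eqref{scales} and summing over $N>M$ gives \eqref{c2}.

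For $M\ge A/16$ we have $P_Mg=P_M(\psi_bP_{>M/64}u)$, which proves the bound on the first term in \eqref{c5}. Since $\|g\|_{H^1}\lesssim R^{1/2}$ and $\log A\le2\lambda$, we obtain from \eqref{c2} and \eqref{betasum}
\[
\sum_\mu\mu\|P_\mu g\|_{L^2}\lesssim(\log A)^{1/2}\|g\|_{H^1}+\sum_{\mu\ge A}\mu\beta_\mu\lesssim A^{1/2}.
\]
By Bernstein's inequality the left side controls $\|g\|_{L^\infty}$, and $\|u\|_{L^\infty}\le\sup_b\|\psi_bu\|_{L^\infty}$. This proves \eqref{c3}, which is a version of the inequality of \cite{BG}.

Next,
\[
\LL g=\psi_b\NN+h,\qquad h=2\partial_x(\psi_b'u)-\psi_b''u .
\]
By \eqref{c1} and \eqref{c3}, $\|\psi_b\NN\|_{H^1}\lesssim AR^{1/2}$ and $\|h\|_{L^2}\lesssim R^{1/2}$. So the left side of \eqref{c4} is bounded by a constant times
\[
M^{-1}(\log M)^{1/2}AR^{1/2}+R^{1/2}\lesssim(R\log A)^{1/2}\lesssim A^{1/2}.
\]

It remains to bound the second term in \eqref{c5}. Put $u^\flat=P_{\le M/64}u$, $u^\sharp=u-u^\flat$ and $\NN^\sharp=\NN-|u^\flat|^2u^\flat$. By \eqref{c3},
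\begin{equation}\label{sharp}
|\NN^\sharp|\lesssim A|u^\sharp| .
\end{equation}
The spectra of $u^\flat$ and $|u^\flat|^2u^\flat$ lie in $|\xi|\le3M/32$. So in $P_M\LL g$ we may replace $u$ by $u^\sharp$ and $\NN$ by $\NN^\sharp$. Hence $\|P_M\LL g\|_{L^2}\lesssim(A+M)\|u^\sharp\|_{(1,b)}$, as required.
\end{proof}

\section{The Quadrilinear Building Block}\label{sec-block}

For a bounded time interval $I$ we set
\[
\|v\|_{S(I)}=\frac1{|I|}\int_I\|v(t)\|_{L^2}\,dt+\int_I\|\LL v(t)\|_{L^2}\,dt .
\]

\begin{proposition}\label{quad}
Let $N_1,\dots,N_4$ be dyadic, and let $M\ge M'\ge\mu\ge\mu'$ be their decreasing rearrangement. Suppose that $v_j$ has spatial spectrum in the support of the symbol of $P_{N_j}$, and that $|I|\le1/M$. Then
\begin{equation}\label{quadest}
\Big|\int_I\Lambda(v_1,v_2,v_3,v_4)\,dt\Big|\lesssim\frac{\mu\,\mu'\log M}{N^2}\prod_{j=1}^4\|v_j\|_{S(I)} .
\end{equation}
The left side vanishes unless $M\ge N/2$ and $M'\ge M/8$.
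\end{proposition}

\begin{proof}
If $\sigma\ne0$, then some $|\xi_j|>N/2$, so $M\ge N/2$. On $\Gamma$ we have $M/2\le6M'$, so $M'\ge M/8$. This proves the last assertion.

Let $t_0$ be the left endpoint of $I$. Then $\|v(t_0)\|_{L^2}\le\|v\|_{S(I)}$, and on $I$
\[
v(t)=e^{i(t-t_0)\Delta}v(t_0)-i\int_I\mathbf 1_{\{t'\le t\}}\,e^{i(t-t')\Delta}\LL v(t')\,dt' .
\]
By Minkowski's inequality it is therefore enough to prove \eqref{quadest} for free waves $v_j=e^{it\Delta}f_j$ with $\|f_j\|_{L^2}=1$, on an arbitrary interval of length at most $1/M$. By \eqref{omega}, the left side is then at most
\[
\int_\Gamma|\sigma|\,\min\Big(\frac1M,\frac1{|k\cdot l|}\Big)\prod_{j=1}^4|\widehat{f_j}(\xi_j)| .
\]

The permutations $(13)$, $(24)$ and $(12)(34)$ preserve $\Gamma$, $|\sigma|$ and $|k\cdot l|$. So we may assume that $N_4=\mu'$, and restrict the integral to $|l|\le|k|$. Then Lemma \ref{symbol} applies. Fix $\xi$ in the support of $\widehat{f_4}$ and let
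\[
F=|\widehat{f_1}(\xi+\cdot)|,\qquad G=|\widehat{f_3}(\xi+\cdot)|,\qquad H=|\widehat{f_2}(\xi+\cdot)| .
\]
Since $\|\widehat{f_4}\|_{L^1}\lesssim\mu'$, it suffices to show that $\mathcal T_1+\mathcal T_2\lesssim\mu\log M$, where
\begin{align*}
\mathcal T_1&=\iint F(k)G(l)H(k+l)\,dk\,dl,\\
\mathcal T_2&=\iint_{|l|\le|k|}\min(\mu,|k|)\,|l|\,\min\Big(\frac1M,\frac1{|k\cdot l|}\Big)F(k)G(l)H(k+l)\,dk\,dl .
\end{align*}

One of $F,G,H$ is supported in a disc of radius $2\mu$, and so has $L^1$ norm $O(\mu)$. Young's inequality gives $\mathcal T_1\lesssim\mu$.

In $\mathcal T_2$ we have $|l|\le|k|\le4M$. Hence
\[
\min\Big(\frac1M,\frac1{|k\cdot l|}\Big)\lesssim\sum_{4M\le L\le16M^2}L^{-1}\,\mathbf 1_{\{|k\cdot l|\le L\}},
\]
where the sum has $O(\log M)$ dyadic terms. We localize to $k\in\mathcal A_{K_1}$ and $l\in\mathcal A_{K_2}$, with $K_2\le K_1\le4M$, and apply Lemma \ref{count}. This gives
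\[
\mathcal T_2\lesssim\log M\sum_{K_1}\sum_{K_2\le K_1}\min(\mu,K_1)\Big(\frac{K_2}{K_1}\Big)^{1/2}\lesssim\log M\sum_{K_1}\min(\mu,K_1),
\]
where $K_1$ runs only over the annuli that meet the support of $F$. The terms with $K_1<8\mu$ add up to $O(\mu)$. If $K_1\ge8\mu$, then $|\xi|\le|k|/4$ forces $K_1\sim N_1$, so there are only $O(1)$ such terms. Thus $\mathcal T_2\lesssim\mu\log M$.
\end{proof}

\section{Proof of Proposition \ref{source}}\label{sec-source}

We may assume $T>0$. Write $w=w_{\rho,a}$ and $g_b=\psi_bu$. For $t\le T$ we have $A(t)\le N$ and $\rho\lambda(t)\le N$. Hence \eqref{cells} and \eqref{c2} give
\begin{equation}\label{sumcells}
\int_\R w(b)\,\|P_{>M/64}u(t)\|_{(1,b)}^2\,db\lesssim\beta_M(t)^2,\qquad M\ge N/16 .
\end{equation}

\subsection{Reduction to unit cells}
By the definition of $W$,
\[
\int_\Sigma W\,\overline{Qu}\,P\NN=\int_\R w(b)\,\langle\psi_b^3P\NN,\psi_bQu\rangle\,db .
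\]
We compare the pairing on the right with
\[
\langle P(\psi_b^3\NN),Q(\psi_bu)\rangle=\langle P(|g_b|^2g_b),Qg_b\rangle .
\]
Define $u^\sharp$ and $\NN^\sharp$ as in \eqref{sharp}, with $M=N$. The symbols of $P$ and $Q$ vanish for $|\xi|\le N/8$, and $\frac{3N}{32}+\frac38<\frac N8$. So neither pairing changes if $(u,\NN)$ is replaced by $(u^\sharp,\NN^\sharp)$. By Lemma \ref{comm} and \eqref{sharp}, the two pairings differ by at most a constant times
\[
N^{-1}\|\NN^\sharp\|_{(1,b)}\|u^\sharp\|_{(1,b)}\lesssim\frac{A(t)}N\,\|u^\sharp\|_{(1,b)}^2\le\|u^\sharp\|_{(1,b)}^2 .
\]
The same holds with $P$ and $Q$ exchanged. From \eqref{symm} and \eqref{sumcells} we conclude that
\begin{equation}\label{reduced}
\Big|\int_0^T\src_{P,Q}\,dt\Big|\lesssim\int_0^T\beta_N^2\,dt+\int_\R w(b)\Big|\int_0^T\Lambda(g_b,g_b,g_b,g_b)\,dt\Big|\,db .
\end{equation}
By \eqref{ode}, the first term on the right is $O(\varepsilon\beta_N(T)^2)$.

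\subsection{Estimates on short time intervals}
Decompose each of the four copies of $g_b$ into Littlewood--Paley pieces. Let $\Lambda_{M,b}$ be the sum of the terms whose largest frequency is $M$, so that only $M\ge N/2$ occurs.

For each such $M$, divide $[0,T]$ into $\lceil MT\rceil$ equal intervals $I$. Then $M\le|I|^{-1}\le M+T^{-1}$. By \eqref{c3} and \eqref{c4},
\[
\sum_{\mu\le M}\mu\|P_\mu g_b\|_{S(I)}\lesssim A(T)^{1/2}.
\]
By \eqref{c5} and Cauchy--Schwarz in time, for $M/8\le M'\le M$,
\[
\|P_{M'}g_b\|_{S(I)}^2\lesssim\frac1{|I|}\int_I\|P_{>M'/64}u\|_{(1,b)}^2\,dt .
\]
Proposition \ref{quad} now gives
\[
\Big|\int_I\Lambda_{M,b}\,dt\Big|\lesssim\frac{A(T)\log M}{N^2}\,(M+T^{-1})\sum_{M/8\le M'\le M}\int_I\|P_{>M'/64}u\|_{(1,b)}^2\,dt .
\]

\subsection{Summation}
We sum over $I$ and integrate against $w(b)\,db$, using \eqref{sumcells}. Since $\beta_M=(N/M)^s\beta_N$ and $s>1$, the last term in \eqref{reduced} is bounded by a constant times
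\begin{multline*}
\sum_{M\ge N/2}\frac{A(T)\log M}{N^2}\,(M+T^{-1})\Big(\frac NM\Big)^{2s}\int_0^T\beta_N^2\,dt\\
\lesssim\frac{A(T)\log N}{N}\Big(\int_0^T\beta_N^2\,dt+\frac{\beta_N(T)^2}N\Big).
\end{multline*}
As $N\ge A(T)$, we have $A(T)N^{-1}\log N\le\log A(T)\le2\lambda(T)$, and also $\lambda(T)/N\le R_0^{-1}$. By \eqref{ode}, the right side is therefore $O(\varepsilon\beta_N(T)^2)$. \qed

\section{Proof of Proposition \ref{improve}}\label{sec-improve}

\subsection{The high frequencies}
Let $N\ge A(T)$, $\rho=N/\lambda(T)$ and $a\in\R$. For $t\le T$, \eqref{control} and \eqref{scales} give $\|P_Nu(t)\|_{(\rho)}\le\beta_N(t)$. By \eqref{flux} and \eqref{bern},
\[
|\JJ(P_Nu,P_Nu)|\lesssim\rho^{-1}N\beta_N(t)^2=\lambda(T)\beta_N(t)^2 .
\]
We integrate \eqref{PQid} with $P=Q=P_N$. Using Proposition \ref{source}, \eqref{ode} and \eqref{betasum}, we obtain
\[
\|P_Nu(T)\|_{(\rho,a)}^2\lesssim\|P_N\phi\|_{(N)}^2+\lambda(T)\int_0^T\beta_N^2\,dt+\varepsilon\beta_N(T)^2\lesssim\varepsilon\beta_N(T)^2 .
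\]
Taking the supremum over $a$ proves \eqref{imp1}.

\subsection{The local energy}
Now let $\rho=R(T)$ and $a\in\R$. We estimate the terms in \eqref{energyid} at a time $t\le T$. By \eqref{c1}, $\|u\|_{(\rho)}+\|\nabla u\|_{(\rho)}\lesssim\rho^{1/2}$. Together with \eqref{W} and \eqref{c3}, this shows that the last integral in \eqref{energyid} is $O(A(t))$.

We write $\JJ(-\Delta u,u)=\sum_N\JJ(-\Delta P_Nu,u)$. Because $\widehat W$ is supported in $[-\frac12,\frac12]$, the second argument may be replaced by $\widetilde P_Nu$ when $N\ge8$. There are three ranges of frequencies.

\medskip
\noindent{\bf Case 1: $N<A(t)$.} These terms add up to $\JJ(-\Delta P_{\le N_0}u,u)$ for some $N_0<A(t)$. By \eqref{flux} and \eqref{bern}, this is $O(A(t))$.

\medskip
\noindent{\bf Case 2: $A(t)\le N<A(T)$.} Here $N/\rho\le\lambda(T)$. By \eqref{flux} and \eqref{c2},
\[
|\JJ(-\Delta P_Nu,\widetilde P_Nu)|\lesssim\frac{N^3}\rho\Big(1+\frac{\rho\lambda(t)}N\Big)\beta_N(t)^2\lesssim\lambda(T)N^2\beta_N(t)^2 .
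\]
By \eqref{betasum}, the sum over this range is $O(\lambda(T)R(t))$.

\medskip
Since $A(t)\le\lambda(T)R(t)$, all the terms considered so far are $O(\lambda(T)R(t))$. By \eqref{ode}, their integral over $[0,T]$ is $O(\varepsilon R(T))$.

\medskip
\noindent{\bf Case 3: $N\ge A(T)$.} Here $\rho\le N/\lambda(T)$, and we integrate in time before taking absolute values. Let $(P,Q)$ be the second pair in \eqref{pairs}. By \eqref{PQid},
\[
\int_0^T\JJ(-\Delta P_Nu,\widetilde P_Nu)\,dt=N^2\Big[\re\int_\Sigma W\,Pu\,\overline{Qu}\,\Big]_{t=0}^{t=T}-N^2\int_0^T\src_{P,Q}\,dt .
\]
At $t=0$ and $t=T$ we have $\|Pu\|_{(\rho)}\lesssim\varepsilon^{1/2}\beta_N(T)$, by \eqref{betasum} and \eqref{imp1} respectively. At both times $\|Qu\|_{(\rho)}\lesssim\beta_N(T)$, by \eqref{c2}. With Proposition \ref{source}, the right side is $O(\varepsilon^{1/2}N^2\beta_N(T)^2)$. By \eqref{betasum}, the sum over $N\ge A(T)$ is $O(\varepsilon^{1/2}R(T))$.

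\medskip
We integrate \eqref{energyid} and use \eqref{W} and \eqref{E0}:
\[
\int_\Sigma w_{\rho,a}\,e(T)\le c_0\int_\Sigma We(0)+C\varepsilon^{1/2}R(T)\le(E_0+C\varepsilon^{1/2})R(T).
\]
Taking the supremum over $a$ proves \eqref{imp2}. \qed

\end{document}
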